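# Degeneration to Jacobi groups and local geometric Langlands with restricted variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over $\mathbb C$. We prove that the 2-category of categorical representations of $G(\!(t)\!)$ with restricted variation is equivalent to $2\text{-IndCoh}_{\rm Nilp}$ of the stack of $\check G$-local systems with restricted variation on the punctured disc. This is the de Rham form of a conjecture of Gaitsgory. There is no restriction on $G$ or on the ramification. The main tool is a degeneration of the loop group to a loop Jacobi group, along which the wild Hecke categories stay constant.

## 0. Introduction

### 0.1. Motivation: from the long intertwining functor to a classification

Let $G$ be a connected reductive group over $\mathbb C$, with dual group $\check G$ and loop group $\mathcal LG$. Write $\mathcal LG\text{-mod}$ for the 2-category of DG categories with a strong $\mathcal LG$-action. Let $U,U^-$ be the unipotent radicals of two opposite parabolics. Our starting point is a theorem of L. Chen.

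**Fact 1** ([Che, Theorem 3]). *For $C=\mathrm D(\mathrm{Gr}_G)$, the long intertwining functor $C^{\mathcal LU}\to C_{\mathcal LU^-}$ is an equivalence.*

S. Raskin had proposed this for every $C$, as a categorical second adjointness, and [Che] reports a counterexample of D. Yang. One would therefore like to isolate a well-behaved class of categorical representations and classify it. One part of the classification is known.

**Fact 2** ([Bez], [CD]). *The $\mathcal LG$-categories generated by their Iwahori invariants are the module categories over $\mathrm{IndCoh}$ of the completed Steinberg stack of $\check G$.*

**Question.** *What is the classification for arbitrary ramification?*

In the $\ell$-adic setting, D. Gaitsgory conjectures an answer [Gai, Conjecture 2.6.10]: there exists an equivalence between the restricted categorical representations and $2\text{-IndCoh}_{\rm Nilp}(\mathrm{LS}^{\rm restr}_{\check G})$. We prove this for D-modules.

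### 0.2. Main theorems

A *type* is a compact open subgroup of $\mathcal LG$ with a character. It is built from the irregular class of a formal $\check G$-connection and the eigenvalues of its formal monodromy (§1.1). Types make sense over every algebraically closed field $k\supset\mathbb C$.

**Theorem 1.** *Every nonzero $\mathcal LG$-category contains a type over some $k$.*

We say that a category has *restricted variation* if the parameters of all its types are defined over $\mathbb C$, so that they do not move in families.

**Theorem 2.** *For every connected reductive group $G$ there is an equivalence of 2-categories*
$$\mathcal LG\text{-mod}_{\rm restr}\ \simeq\ 2\text{-IndCoh}_{\rm Nilp}\big(\mathrm{LS}^{\rm restr}_{\check G}\big).$$
*Both sides are products of blocks indexed by semisimple $\check G$-local systems $\sigma$ on the punctured disc. The equivalence preserves irregular classes.*

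Call $C$ *cuspidal* if $C_{\mathcal LU}=0$ for all proper parabolics.

**Theorem 3.** *A nonzero category in the block of $\sigma$ is cuspidal if and only if $\sigma$ is irreducible.*

For example, if $G$ is semisimple and $\sigma$ is irreducible, the block is $\mathrm{Rep}(\mathrm{Aut}\,\sigma)\text{-mod}$. In general the block depends only on the possibly disconnected group $\mathrm{Aut}\,\sigma$.

### 0.3. The method and earlier work

**Types.** Our types are analogues of those of Yu and Kim–Yu [Yu], [KY]. Theorem 1 follows the pattern of the exhaustion theorems [Kim], [Fin]. Its first step is Yang's categorical Moy–Prasad theory [Yan].

**Reduction to depth zero.** For $p$-adic groups this is the theorem of [AFMO], which involves the quadratic twist of [FKS]. The categorical version is stated as an expectation in [DLYZ, §1.1], with references to work of J. Xia and D. Yang. Regular principal series types were geometrized in [KS].

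We deform $\mathcal LG\times\mathbb G_a$ to the semidirect product of the loop group of a twisted Levi subgroup with a Heisenberg group. The invertibility of long intertwining functors shows that the Hecke category is constant along this family. On the special fiber, the Weil representation removes the Heisenberg group.

**Depth zero.** Twisted Levi subgroups are usually non-split, so the results of [Bez] and [DT] for split groups do not suffice. Dhillon, Li, Yun and Zhu [DLYZ] describe the Hecke categories of non-split groups by Soergel bimodules, and announce a spectral description. We prove the spectral description that we need.

Our argument uses the tilting method of [BY], the generically graded bimodules of [Abe], and the idea from [DLYZ] of an affine Whittaker model with extra symmetry. We match this model with the Steinberg section of the dual group. The symmetries on the two sides come from dual Coxeter tori.

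### 0.4. Scope

To our knowledge, no proof of Theorem 2 has appeared. Significant progress by Dhillon, Varshavsky and Yang is mentioned in [Gai]. We have not seen that work, and it may overlap with ours.

We do not treat $\ell$-adic sheaves in positive characteristic. Our equivalence depends on auxiliary choices. We do not prove its compatibility with Whittaker models, fusion, or spectral Eisenstein functors.

### 0.5. Organization of this paper

Section 1 contains the definitions and precise statements, and Section 2 the preparations. The reduction to depth zero is proved in Section 3, and the depth zero equivalence in Section 4. Section 5 proves exhaustion and the block decomposition.

### 0.6. Notations and conventions

DG categories are cocomplete and functors are continuous. For actions of placid group indschemes, possibly over a base, we follow [Che, Appendix B]. We use untwisted D-modules; the critical twist is integral and gives an equivalent 2-category. Convolution is written $*$ or by juxtaposition.

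Put $F=\mathbb C(\!(t)\!)$, and let $\varsigma$ be the automorphism $t^j\mapsto e^{2\pi ij}t^j$ of $\bar F$. Fix a maximal torus $T$ with Weyl group $W$. Fix a nondegenerate invariant form $(\ ,\ )$ on $\mathfrak g$, which identifies $\mathfrak t$ with $\check{\mathfrak t}$. For $a,b\in\mathfrak g(\bar F)$, let $\psi_a(b)$ be the constant term of $(a,b)$. Additive characters define character sheaves through the exponential D-module.

If a torus $A$ acts on a category, its *$\chi$-monodromic part* is the full subcategory generated by $(A,\chi)$-equivariant objects. Its *monodromic part* is the sum of these over all $\chi$. The projection onto either is convolution with an idempotent of $\mathrm D(A)$, and taking either part commutes with limits and colimits of categories.

## 1. Statements of the results

### 1.1. Categorical players

**Definition 1.1.1.** A *polar datum* $(n,Q)$ consists of an element $n\in G$ of finite order and a finite sum $Q=\sum_{j\in\mathbb Q_{>0}}Q_jt^{-j}$. The $Q_j\in\mathfrak g$ are required to be commuting and semisimple, with $\varsigma Q=\theta Q$ for $\theta:=\mathrm{Ad}_n$.

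Let $L=Z_G(Q)$, and let $\mathfrak m$ be the orthogonal complement of $\mathfrak l$. For sufficiently divisible $e$, define $\mathbf G$, $\mathbf L$ and $V$ by the equation $\varsigma=\theta$ inside $G(\!(t^{1/e})\!)$, $L(\!(t^{1/e})\!)$ and $\mathfrak m(\!(t^{1/e})\!)$. Thus $\mathrm{Lie}\,\mathbf G=\mathfrak L\oplus V$, where $\mathfrak L=\mathrm{Lie}\,\mathbf L$.

Write $n=e^{2\pi i\mu}$ with $\mu$ a rational cocharacter. Conjugation by $t^\mu$ identifies $\mathcal LG$ with $\mathbf G$, canonically up to $G(F)$-conjugation.

**Construction 1.1.2.** Let $x$ be a real cocharacter of $L^\theta$. Let $v\in\mathfrak g$ be an eigenvector for $x$, of weight $m$, and for $\mathrm{ad}\,Q$. Let $r_v$ be the pole order of its $\mathrm{ad}\,Q$-eigenvalue, so $r_v=0$ exactly when $v\in\mathfrak l$. Put
$$\mathrm{depth}(vt^j)=m+j,\qquad \deg(vt^j)=m+j-r_v/2 .$$
Subscripts, as in $V_{x,>0}$ and $V_{x,0}$, refer to the degree. Set $\omega(a,b)=\psi_Q([a,b])$. Pole orders satisfy the ultrametric inequality, which gives:

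- **(1.1)** $\deg[a,b]\ge\deg a+\deg b$, with strict inequality if $a,b\in V$.
- **(1.2)** $\omega(\mathfrak L,-)=0$, and $\omega(a,b)=0$ if $\deg a+\deg b>0$. Moreover $\omega$ pairs $V_{x,d}$ perfectly with $V_{x,-d}$.

Let $r\ge0$ be smaller than every $j$ with $Q_j\neq 0$. Put
$$\mathfrak k_x=\mathfrak L_{x,\ge0}\oplus V_{x,\ge0},\qquad \mathfrak k^+_{x,r}=\mathfrak L_{x,>r}\oplus V_{x,>0}.$$
These are the Lie algebras of connected subgroups $K_x\supset K^+_{x,r}$ of $\mathbf G$. The second is pro-unipotent and normal in the first, and $\psi_Q$ is a $K_x$-invariant character of it. We write $K_x^+=K^+_{x,0}$.

Choose a $\theta$-stable Borel pair $(B_L,T)$ of $L$. Then $A=(T^\theta)^\circ$ is a maximal torus of $L^\theta$. Degrees are affine functions of $x\in\mathcal A:=X_*(A)_{\mathbb R}$. The zero sets of the non-constant ones are the *walls*. They cut $\mathcal A$ into *chambers*, which we name by any of their points.

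**Definition 1.1.3.** A *type* is a tuple $\tau=(n,Q,x,\chi)$, where $x$ lies in a chamber and $\chi$ is a character sheaf on $A$. For $C\in\mathcal LG\text{-mod}$, let $C^\tau$ be the $\chi$-monodromic part of $C^{K_x^+,\psi_Q}$. We say that $C$ *contains* $\tau$ if $C^\tau\ne0$.

Let $\mathcal H_\tau$ be the monoidal category obtained from $\mathrm D(\mathcal LG)$ by imposing these conditions on both sides. It acts on $C^\tau$.

An *irregular class* is a $\varsigma$-stable $W$-orbit of sums $Q$ with coefficients in $\mathfrak t$. For each class, fix a representative $Q$ and a pinning of $L$. There is a unique element of $W$ that sends $Q$ to $\varsigma Q$ and preserves $B_L$. Fix a lift $n$ of it that has finite order and preserves the pinning. We call $(n,Q)$ a *normal datum*, and put $W_0=W_L^\theta$.

Every type is conjugate to a type for a normal datum. Indeed, after conjugating by $G$, its finite order element lies in $Tn$. Conjugating by $zt^\lambda$, for suitable $z\in T$ and $\lambda\in X_*(A)_{\mathbb Q}$, then changes this element to $n$. The *parameter* of the type is its irregular class together with the orbit $W_0\chi$.

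**Definition 1.1.4.** An $\mathcal LG$-category $C$ has *restricted variation* if, for every algebraically closed $k\supset\mathbb C$, the parameter of every type contained in $C_k:=C\otimes\mathrm{Vect}_k$ is defined over $\mathbb C$.

### 1.2. Spectral players

Let $\sigma$ be a semisimple $\check G$-local system on the punctured disc, with automorphism group $H$. The differential Galois group of $F$ is the product of a pro-reductive group and $\mathbb G_a$. Hence the stack $\mathrm{LS}^{\rm restr}_{\check G}$ of [AGKRRV] has one component for each $\sigma$, namely the completion $(\mathfrak h/H)^\wedge$ along the nilpotent cone.

For a normal datum, let $\theta$ also denote the dual pinned automorphism of $\check L$. Put $\check A=\check T/(1-\theta)\check T$. We identify character sheaves on $A$ with points of $\mathfrak a^*/X^*(A)=\check A$ by the Mellin transform. We normalize its sign so that translation by $z\in A$ corresponds to the character $z$ of $X^*(A)$.

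By the Levelt–Turrittin theorem [BV], semisimple local systems with irregular class $Q$ correspond to semisimple $\check L$-conjugacy classes in $\check L\theta$. These are indexed by $\check A/W_0$. If $\sigma$ corresponds to $\chi$, and $\dot\chi\in\check T$ is a lift, then $H=Z_{\check L}(\dot\chi\theta)$.

Put $B_H=H\cap\check B_L$, and consider the convolution category
$$\mathcal S_\sigma=\mathrm{IndCoh}\big((\mathfrak b_H/B_H\times_{\mathfrak h/H}\mathfrak b_H/B_H)^\wedge\big).$$
The conormal variety of the Grothendieck–Springer map is the nilpotent cone in $T^*(\mathfrak h/H)$. We take the resulting presentation as the definition of the spectral side:
$$2\text{-IndCoh}_{\rm Nilp}(\mathrm{LS}^{\rm restr}_{\check G})=\prod_\sigma\mathcal S_\sigma\text{-mod}.$$

### 1.3. The equivalences

Fix a normal datum. Let $I\subset\mathbf L$ be the standard Iwahori subgroup, with pro-unipotent radical $I^+$. Let $x_0$ be a chamber inside its alcove, which we call the base alcove. Let $\mathcal H^0_\chi\subset \mathrm D(I^+\backslash\mathbf L/I^+)$ consist of the objects that are $\chi$-monodromic on both sides.

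**Theorem 1.3.1.** *There are an integer $d\ge0$ and a $W_0$-invariant $\eta\in\check A$ with $\eta^2=1$, such that for every $\chi$ there is a monoidal equivalence*
$$\mathcal H_{(n,Q,x_0,\chi\eta)}\simeq\mathcal H^0_\chi\otimes\mathrm{End}(\mathrm D(\mathbb A^d)).$$

**Theorem 1.3.2.** *If $\sigma$ corresponds to $(Q,\chi)$, there is a monoidal equivalence $\mathcal H^0_\chi\simeq\mathcal S_\sigma$.*

For each $\sigma$ choose such a $\chi$, and put $\tau_\sigma=(n,Q,x_0,\chi\eta)$.

**Theorem 1.3.3.** *The functor $C\mapsto(C^{\tau_\sigma})_\sigma$ is an equivalence*
$$\mathcal LG\text{-mod}_{\rm restr}\simeq\prod_\sigma\mathcal H_{\tau_\sigma}\text{-mod}.$$

These three statements imply Theorem 2. Indeed, $\mathrm D(\mathbb A^d)$ is dualizable and has $\mathrm{Vect}$ as a retract, so $\mathrm{End}(\mathrm D(\mathbb A^d))$ is Morita equivalent to $\mathrm{Vect}$.

## 2. Preparations

The results of this section hold over every algebraically closed $k\supset\mathbb C$.

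### 2.1. Supports of Hecke categories

**Lemma 2.1.1.** *Every element of $Q+(\mathfrak k_x^+)^\perp$ is $K_x$-conjugate to an element of $Q+\mathfrak L_{x,\ge0}$.*

*Proof.* Define the *codegree* of $vt^j$ as its depth plus $r_v/2$. Then $(\mathfrak k_x^+)^\perp$ is the part of codegree $\ge0$. The operator $\mathrm{ad}\,Q$ maps $V_{x,\ge d}$ onto the part of $V$ of codegree $\ge d$.

For eigenvectors with nonzero bracket we have $r_{v'}\le\max(r_v,r_{[v,v']})$. So if $a\in V_{x,\ge d}$ and $b$ has codegree $\ge0$, then $[a,b]$ has codegree $\ge d$, and its $V$-component has codegree $>d$.

Now let $b$ have codegree $\geq0$, and suppose that its $V$-component $b_V$ has codegree $\ge d\ge0$. Choose $a\in V_{x,\ge d}$ with $[a,Q]=-b_V$. Then $e^{\mathrm{ad}\,a}(Q+b)=Q+b'$, where $b'$ has codegree $\geq 0$ and $b'_V$ has codegree $>d$. The degrees form a discrete set, so this iteration converges. ∎

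**Lemma 2.1.2.** *Let $(K_x^+,\psi_Q)$ and $(K'^+_{x'},\psi_{Q'})$ come from two polar data, viewed inside $\mathcal LG$. Suppose that the two characters agree on $K_x^+\cap gK'^+_{x'}g^{-1}$. Then some element of $K_xgK'_{x'}$ carries $Q'$ to $Q$.*

*Proof.* The hypothesis says that $Q+(\mathfrak k_x^+)^\perp$ meets $\mathrm{Ad}_g(Q'+(\mathfrak k'^+_{x'})^\perp)$. By Lemma 2.1.1 we can change $g$ in its double coset so that $Q+b=\mathrm{Ad}_g(Q'+b')$, with $b\in\mathfrak L_{x,\ge0}$ and $b'\in\mathfrak L'_{x',\ge0}$.

In a faithful representation, $b$ has integral eigenvalues and commutes with the semisimple operator $Q$. So $Q$ acts on each generalized eigenspace of $Q+b$ by the polar part of the eigenvalue. The same holds for $Q'$, whence $Q=\mathrm{Ad}_gQ'$. ∎

**Notation 2.1.3.** Fix a normal datum. Let $N\subset\mathbf L$ consist of the elements $mt^\lambda$ with $m\in N_L(T)$ and $\lambda\in X_*(A)_{\mathbb Q}$. Then $N/A$ is the Iwahori–Weyl group $\widetilde W=X_*(T)_\theta\rtimes W_0$. It acts on $\mathcal A$, and a lift $\dot w$ conjugates $K_x^+$ to $K^+_{wx}$.

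For $y\in\mathcal A$, let $M_y\subset\mathbf L$ be the connected reductive group with Lie algebra $\mathfrak L_{y,0}$. Embed $K_y^+$ in $K_y\times\mathbb G_a$ as the graph of $-\psi_Q$. The quotient is the *Jacobi group*
$$J_y=M_y\ltimes\mathrm{Heis}(V_{y,0}).$$
Call a category or an object *genuine* if the central $\mathbb G_a$ acts on it by the exponential. Thus $C^{K_y^+,\psi_Q}$ is a genuine $J_y$-category.

The space $V_\circ=V_{y,0}^A$ and the centralizer $K_\circ$ of $A$ in $K_y$ do not depend on $y$. Put $J_\circ=N\ltimes\mathrm{Heis}(V_\circ)$. A genuine $f\in\mathrm D(J_\circ)$ defines an object of $\mathrm D(\mathbf G)$ supported on $NK_\circ$.

Let $e_x\in\mathrm D(\mathbf G)$ be the idempotent of $(K_x^+,\psi_Q)$. If $f$ is supported on the component $w$, then $fe_x\simeq e_{wx}f$.

**Corollary 2.1.4.**

1. *For chambers $x,x'$, the category $e_x\mathrm D(\mathbf G)e_{x'}$ is generated by the objects $e_xfe_{x'}$. If $y$ lies in the closure of both chambers, objects supported on $K_y$ only require $f$ supported on $J_\circ\cap J_y$.*
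2. *If $\tau$ and $\tau'$ have different parameters, no nonzero object of $\mathrm D(\mathcal LG)$ satisfies the condition $\tau$ on the left and $\tau'$ on the right.*

*Proof.* By Lemma 2.1.2 and the Bruhat decomposition of $\mathbf L$, the $!$-fibers of a bi-equivariant object vanish outside the double cosets
$$K_x\dot wK_{x'}=K_x^+\dot wK_\circ K_{x'}^+ .$$
A bounded subset of $\mathbf G$ meets finitely many of these. So an object with bounded support is a finite extension of $*$-extensions from single double cosets. Those are the objects $e_xfe_{x'}$, which proves (1).

For different irregular classes, (2) follows from Lemma 2.1.2. For equal ones, (1) shows that the left and right monodromies differ by an element of $W_0$. ∎

### 2.2. The Weil category

For a symplectic Tate space $E$, let $\mathcal W(E)$ be the category of D-modules on a discrete Lagrangian. Equivalently, it is the category of discrete modules over the Weyl algebra of $E$. We use the categorical Weil representation in the following form; see [LL], and [BDFRT], [Ras2] for D-modules.

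**Fact 2.2.1.**

1. *Genuine D-modules on $\mathrm{Heis}(E)$ form the category $\mathrm{End}(\mathcal W(E))$. So $C'\mapsto C'\otimes\mathcal W(E)$ identifies DG categories with genuine $\mathrm{Heis}(E)$-categories. For an isotropic lattice $E'$ we have $\mathcal W(E)^{E'}=\mathcal W(E'^\perp/E')$.*
2. *If $E$ is finite-dimensional, the action extends to $\mathrm{Sp}(E)\ltimes\mathrm{Heis}(E)$. If $E$ is a symplectic $F$-vector space, it extends to $\mathcal L\mathrm{Sp}(E)\ltimes\mathrm{Heis}(E)$ at level $-1/2$ with respect to the determinant extension. In both cases the group acts through automorphisms of the Weyl algebra, and its Lie algebra through Hamiltonians of degree at most two.*

**Lemma 2.2.2.** *The action of $\mathrm{Heis}(V)$ on $\mathcal W(V)$ extends to an untwisted action of $\mathbf L\ltimes\mathrm{Heis}(V)$. The group $I$ acts on $\mathcal W(V)^{V_{x_0,>0}}=\mathcal W(V_\circ)$ through a $W_0$-invariant character sheaf $\eta$ of $A$ with $\eta^2=1$.*

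*Proof.* The group $\mathbf L$ preserves two nondegenerate $F$-bilinear forms on $V$: the symplectic form $(Q,[a,b])$ and the symmetric form $(a,b)$. On an orthogonal loop group, the determinant extension has a square root, the Pfaffian [BD, §4]. We forget its $\mathbb Z/2$-grading. This changes its square only by a locally constant cocycle, which does not affect twisted D-modules. So level $-1/2$ becomes an integral level on $\mathbf L$, and it can be removed.

The group $I$ acts trivially on $V_\circ=V_{x_0,\ge0}/V_{x_0,>0}$. Hence its normally ordered Hamiltonians kill the vectors annihilated by $V_{x_0,>0}$. So $I$ acts trivially on $\mathcal W(V_\circ)$ for the splitting of the determinant extension given by a Lagrangian lattice containing $V_{x_0,>0}$.

This splitting differs from the square of a splitting of the Pfaffian extension by an algebraic character of $I$. That character factors through $A$, and half of it is $\eta$.

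Averaging gives $A$-linear equivalences between the categories $\mathcal W(V)^{V_{x,>0}}$ for different chambers $x$. Therefore $\eta$ is $W_0$-invariant. ∎

### 2.3. Long intertwining functors

**Lemma 2.3.1.** *Let $C$ be a genuine $J_y$-category, and let $x$ be a chamber with $y$ in its closure.*

1. *If $C\ne0$, then $e_xC\ne0$.*
2. *Suppose that $y$ lies on exactly one wall, and let $x'$ be the other adjacent chamber. Then $e_{x'}:e_xC\to e_{x'}C$ is an equivalence on monodromic parts. Its inverse is convolution with an object of $\mathrm D(J_y)$.*

*Proof.* Write $C=C'\otimes\mathcal W(V_{y,0})$, where $C'$ is an $M_y$-category. The image of $K_x^+$ in $J_y$ is $U_x\ltimes E_x$. Here $U_x$ is a maximal unipotent subgroup of $M_y$, and $E_x$ is isotropic with $E_x^\perp/E_x=V_\circ$. Hence
$$e_xC=C'^{\,U_x}\otimes\mathcal W(V_\circ),$$
where $A$ acts on the second factor by a character sheaf. Part (1) follows, because taking $U_x$-invariants is conservative on $M_y$-categories [BGO].

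In (2), $E_x$ and $E_{x'}$ are in duality, so averaging between them is an equivalence. What remains is the long intertwining functor $C'^{\,U_x}\to C'^{\,U_{x'}}$ for a group of semisimple rank at most one. Its kernel is invertible in the monodromic Hecke category ([BY], [LY], [DLYZ]). ∎

**Lemma 2.3.2.** *If no wall separates the chamber $x'$ from both $x$ and $x''$, then $e_xe_{x'}e_{x''}\simeq e_xe_{x''}$.*

*Proof.* We have $\mathfrak k^+_{x'}=(\mathfrak k^+_{x'}\cap\mathfrak k^+_x)+(\mathfrak k^+_{x'}\cap\mathfrak k^+_{x''})$. The groups are pro-unipotent, so $K^+_{x'}$ is the product of the two intersections. Thus $e_{x'}$ is the product of their idempotents, which are absorbed by $e_x$ and $e_{x''}$. ∎

Following a minimal gallery, we obtain:

**Corollary 2.3.3.** *For any $\mathbf G$-category $C$ and any chambers $x,x'$, the functor $e_{x'}:e_xC\to e_{x'}C$ is an equivalence on monodromic parts. In particular, up to equivalence, $C^\tau$ depends only on the parameter of $\tau$.*

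## 3. Proofs - I

In this section we fix a normal datum and prove Theorem 1.3.1.

### 3.1. The degeneration

Let $\mathcal G\to\mathbb A^1=\mathrm{Spec}\,\mathbb C[\epsilon]$ be the deformation of $G$ to the normal cone of $L$. It is a smooth affine group scheme containing $L\times\mathbb A^1$. Its nonzero fibers are $G$, and its zero fiber is $L\ltimes\mathfrak m$. We have
$$\mathrm{Lie}\,\mathcal G=\mathfrak l[\epsilon]\oplus\epsilon\,\mathfrak m[\epsilon],\qquad(\mathrm{Lie}\,\mathcal G)^*=\mathfrak l[\epsilon]\oplus\epsilon^{-1}\mathfrak m[\epsilon].$$

Let $q$ be central in $\mathfrak l$. The function $h\mapsto\mathrm{Ad}_hq-q$ vanishes on $L$. Its $\mathfrak l$-component vanishes there to second order, because $[\mathfrak g,q]\subset\mathfrak m$. Hence
$$\mu_q(h)=\epsilon^{-2}(\mathrm{Ad}_hq-q)$$
extends to a crossed homomorphism $\mathcal G\to(\mathrm{Lie}\,\mathcal G)^*$ that vanishes on $L$.

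Put $\tilde Q=\sum_jQ_jt^{-j}/j$. Consider the $\theta$-twisted loop group of $\mathcal G$, a placid group indscheme over $\mathbb A^1$. On it, define
$$\beta(g,h)=\mathrm{Res}\,\langle\mu_{\tilde Q}(h),\,g^{-1}dg\rangle ,$$
where $\mathrm{Res}$ is the coefficient of $dt/t$. This is the cup product of two crossed homomorphisms, so it is a 2-cocycle. Let $\widehat{\mathbf G}\to\mathbb A^1$ be the resulting central extension by $\mathbb G_a$. It contains $\mathbf L\times\mathbb A^1$.

Put $\phi(g)=\mathrm{Res}\,(\tilde Q,g^{-1}dg)$. For $\epsilon\ne0$ we have
$$\epsilon^2\beta(g,h)=\phi(gh)-\phi(g)-\phi(h),$$
and integration by parts gives $d\phi_1=\psi_Q$.

Now identify $\mathrm{Lie}\,\widehat{\mathbf G}$ with the constant family $\mathfrak L\oplus V\oplus\mathbb C$, rescaling $V$ by $\epsilon$. Brackets with $\mathfrak L$ are constant, and
$$[a,b]_\epsilon=\epsilon^2[a,b]_{\mathfrak L}+\epsilon[a,b]_V+\omega(a,b)\qquad(a,b\in V).\tag{3.1}$$
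Therefore
$$\widehat{\mathbf G}_1\simeq\mathbf G\times\mathbb G_a,\qquad\widehat{\mathbf G}_0\simeq\mathbf L\ltimes\mathrm{Heis}(V).$$
The first isomorphism is $(g,z)\mapsto(g,z-\phi(g))$.

By (1.1), (1.2) and (3.1), $\mathfrak k_y\oplus\mathbb C$ is a subalgebra for all $\epsilon$, and $\mathfrak k_y^+\oplus0$ is an ideal in it. Elements of positive depth can be exponentiated. So we obtain closed pro-smooth subgroups $\mathcal K_y^+\subset\mathcal K_y\subset\widehat{\mathbf G}$. At $\epsilon=1$, the first is the graph of $-\psi_Q$ on $K_y^+$.

For $a,b\in V_{y,\geq0}$, the terms of (3.1) involving $\epsilon$ have positive degree, by (1.1). This gives the key property of the family:
$$\mathcal K_y/\mathcal K_y^+=J_y\times\mathbb A^1.\tag{3.2}$$
In the same way, $J_\circ\times\mathbb A^1$ is a subquotient of $\widehat{\mathbf G}$.

Let $\mathcal D$ be the category of genuine D-modules on $\widehat{\mathbf G}$, with convolution relative to $\mathbb A^1$. By base change, $!$-restriction to a fiber is a monoidal functor $\rho_\epsilon:\mathcal D\to\mathcal D_\epsilon$.

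We again write $e_x$ for the idempotent of $\mathcal K_x^+$. Genuine objects on $J_y$ or $J_\circ$ are viewed in $\mathcal D$ as constant families. Lemma 2.3.2 holds in $\mathcal D$ with the same proof.

### 3.2. Constancy of the Hecke category

For a chamber $x$, let $\mathcal D(x)$ be the left monodromic part of $e_x\mathcal De_{x_0}$, and define $\mathcal D_\epsilon(x)$ likewise. By (3.2) and Lemmas 2.3.1 and 2.3.2, left convolution with $e_{x'}$ gives equivalences
$$\mathcal D(x)\simeq\mathcal D(x'),\qquad\mathcal D_\epsilon(x)\simeq\mathcal D_\epsilon(x').$$
They commute with $\rho_\epsilon$.

Let $\mathcal E(x)\subset\mathcal D(x)$ be generated under colimits by the objects $e_xfe_{x_0}$, for genuine monodromic $f\in\mathrm D(J_\circ)$.

**Lemma 3.2.1.** *These equivalences restrict to $\mathcal E(x)\simeq\mathcal E(x')$. The subcategory $\mathcal E(x_0)\subset\mathcal D(x_0)$ is monoidal.*

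*Proof.* We may assume that $x$ and $x'$ are adjacent. Let $y$ be a general point of their common face. By Lemma 2.3.1(2) and symmetry, it suffices to show that every constant kernel $\mathsf k\in e_{x'}\mathrm D(J_y)e_x$ maps $\mathcal E(x)$ to $\mathcal E(x')$.

A generator of $\mathcal E(x)$ can be written $e_xe_bf$, with $f$ supported on the component $w$ and $b=wx_0$. Let $x_1\in\{x,x'\}$ be on the same side of the wall as $b$. By Lemma 2.3.2,
$$\mathsf k\,e_xe_bf\simeq(\mathsf k\,e_{x_1})\,e_bf .$$

By Corollary 2.1.4(1), the object $\mathsf k\,e_{x_1}\in\mathrm D(J_y)$ is built by colimits from objects $e_{x'}f'e_{x_1}$. Here $f'$ is supported on a component $s$, which is either $1$ or the reflection in the wall. The chamber $sx_1\in\{x,x'\}$ is on the same side as $sb$. So
$$e_{x'}f'e_{x_1}e_bf\simeq e_{x'}e_{sx_1}e_{sb}f'f\simeq e_{x'}e_{sb}f'f\simeq e_{x'}(f'f)e_{x_0}.$$
This lies in $\mathcal E(x')$, which proves the first claim.

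Left convolution with $f$ maps $\mathcal E(x_0)$ to $\mathcal E(wx_0)$, and $e_{x_0}$ maps the latter back to $\mathcal E(x_0)$. So $\mathcal E(x_0)$ is closed under convolution. The unit of $\mathcal D(x_0)$ is one of its generators. ∎

**Proposition 3.2.2.** *For $\epsilon\in\{0,1\}$, the monoidal functor $\rho_\epsilon:\mathcal E(x_0)\to\mathcal D_\epsilon(x_0)$ is an equivalence.*

*Proof.* We first prove full faithfulness. Let $E=e_{x_0}fe_{x_0}$, with $f$ coherent and supported on the component $w$. It suffices to show that $\rho_\epsilon$ is an isomorphism on $\mathrm{Hom}(E,E')$ for all $E'\in\mathcal E(x_0)$.

Put $x=wx_0$. Under the equivalence $\mathcal E(x)\simeq\mathcal E(x_0)$, the object $E$ comes from $fe_{x_0}$. So we may work in $\mathcal E(x)$ and take $E=fe_{x_0}$.

Now $E$ is a coherent D-module on the closed finite type subscheme $\dot w\mathcal K_{x_0}/\mathcal K^+_{x_0}$ of $\widehat{\mathbf G}/\mathcal K^+_{x_0}$. Hence $E$ and $\rho_\epsilon E$ are compact. We may therefore take $E'=e_xf'e_{x_0}$, with $f'$ supported on a single component $w'$. There are two cases.

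- If $w'\ne w$, then $E'$ is a $*$-pushforward from $\mathcal K_x\dot w'\mathcal K_{x_0}$. This is disjoint from $\dot w\mathcal K_{x_0}$, since $N\cap\mathcal K_{x_0}=A$ in every fiber. By base change, both Hom complexes vanish.
- If $w'=w$, then $E$ and $E'$ are pulled back along a projection with fiber $\mathbb A^1$, by (3.2). Both Hom complexes equal $\mathrm{Hom}(f,f')$.

It remains to see that the image generates. For $\epsilon=1$ this is Corollary 2.1.4(1).

For $\epsilon=0$, every double coset of $\mathcal K_{x_0}$ contains an element $v\dot w$ with $v\in V$. It can support a nonzero bi-equivariant object only if $\omega(v,-)$ vanishes on $V_{x_0,>0}\cap V_{wx_0,>0}$. This means that $v\in V_{x_0,\ge0}+V_{wx_0,\ge0}$, so the double coset is that of $\dot w$. We conclude as in Corollary 2.1.4. ∎

### 3.3. Proof of Theorem 1.3.1

Proposition 3.2.2 gives a monoidal equivalence $\mathcal D_1(x_0)\simeq\mathcal D_0(x_0)$. It matches the idempotents that cut out each monodromy.

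By Fact 2.2.1 and Lemma 2.2.2, the functor $C'\mapsto C'\otimes\mathcal W(V)$ identifies $\mathbf L$-categories with genuine $\widehat{\mathbf G}_0$-categories. Moreover
$$e_{x_0}\big(C'\otimes\mathcal W(V)\big)=C'^{\,I^+}\otimes\mathcal W(V_\circ),$$
where $A$ acts on the second factor by $\eta$. Taking endomorphisms of this 2-functor gives
$$e_{x_0}\mathcal D_0e_{x_0}\simeq\mathrm D(I^+\backslash\mathbf L/I^+)\otimes\mathrm{End}(\mathcal W(V_\circ)).$$
Monodromy $\chi\eta$ on the left corresponds to monodromy $\chi$ on the right. Finally, $\mathcal W(V_\circ)=\mathrm D(\mathbb A^d)$ with $2d=\dim V_\circ$. ∎

## 4. Proofs - II

In this section we prove Theorem 1.3.2. We give axioms that determine a monoidal category, and then check them on both sides.

### 4.1. Combinatorial players

Put $X=X^*(T)$ and $X_*=X_*(T)$. By the Kottwitz isomorphism,
$$\Omega:=\pi_0(\mathbf L)=\pi_1(L)_\theta=X^*(Z(\check L)^\theta).$$
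For $w\in\widetilde W$, write $\bar w\in W_0$ and $[w]\in\Omega$ for its images. Let $\widetilde W_\chi$ be the stabilizer of $\chi$.

Call an affine root $a$ of $\mathbf L$ *integral* if $\chi$ is trivial on $a^\vee:\mathbb G_m\to A$. For $w\in\widetilde W_\chi$, let $\ell(w)$ be the number of integral root hyperplanes that separate the base alcove from its $w$-translate. Let $S_\chi$ be the set of integral reflections of length one. Every $w$ is a product of $\ell(w)$ elements of $S_\chi$ and an element of length zero.

On the dual side, $N_H(\check T)/\check T^\theta$ is the stabilizer $W_{0,\chi}$. Thus $\widetilde W_\chi=X^*(\check T^\theta)\rtimes W_{0,\chi}$.

**Lemma 4.1.1.** *The integral reflections are the elements $t^{j\beta}s_\beta$, where $j\in\mathbb Z$ and $\beta\in X^*(\check T^\theta)$ is a root of $H$.*

*Proof.* This is a statement about simply connected subgroups of relative rank one. Let $O$ be the $\theta$-orbit of simple coroots of such a subgroup. Let $\bar\beta$ be its image in $(X_*)_\theta$, and let $\nu\in X_*(A)=X^*(\check A)$ be its sum. The reflections are the elements $t^{j\bar\beta}s$.

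For a restriction of scalars of $\mathrm{SL}_2$, all of them have coroot $\nu$. The group $H$ has the root $\bar\beta$ exactly when $\nu(\chi)=1$.

For a restriction of scalars of $\mathrm{SU}_3$, the coroot is $2\nu$ for even $j$ and $\nu$ for odd $j$. The pinned involution of $\mathfrak{sl}_3$ acts by $-1$ on the highest root space. So $H$ has the root $\bar\beta$ if $\nu(\chi)=1$, the root $2\bar\beta$ if $\nu(\chi)=-1$, and neither otherwise. ∎

Let $\kappa=s_1\cdots s_l\theta$ be a twisted Coxeter element, with one simple reflection from each $\theta$-orbit. The lattice $X^\kappa$ is the cocharacter lattice of $\check S:=(Z(\check L)^\theta)^\circ$. Define
$$\check\Gamma=\{c\in\check T:\ c\,\kappa(c)^{-1}\in\check S\},\qquad\Gamma=X^*(\check\Gamma).$$

Let $\check A_{\rm sc}$ be the analogue of $\check A$ for the simply connected cover $\check L_{\rm sc}$ of the derived group. Put $\check A'=\check A_{\rm sc}\times\check S$. The isogeny $\check A'\to\check A$ is dual to $A\to A/Z_1$, where $Z_1\subset A$ is the common kernel of the roots of $L$ and of $X^\kappa$.

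For $c=e^{2\pi i\nu}\in\check\Gamma$, write
$$(1-\kappa)\nu=\xi-\xi_0,\qquad\xi\in X,\quad\xi_0\in X^\kappa_{\mathbb C}.\tag{4.1}$$
Let $\zeta(c)\in\check A'$ be the exponential of the image of $-2\pi i\xi$. This is a well-defined surjection
$$\zeta:\check\Gamma\to\ker(\check A'\to\check A)=\mathrm{Hom}(Z_1,\mathbb G_m),\qquad c\mapsto\xi^{-1}|_{Z_1}.$$

Let $\Lambda\in\mathfrak L$ be a sum of nonzero root vectors for all the simple affine roots.

**Lemma 4.1.2.** *There is an embedding $\Gamma\subset N$ whose image fixes $\Lambda$ and preserves the base alcove. The induced map $\Gamma\to\Omega$ is the natural surjection, with kernel $Z_1$. Restriction of characters from $\Gamma$ to $Z_1$ is $\zeta$. In particular, $\ker\zeta=Z(\check L)^\theta$.*

*Proof.* Let $y$ be a rational point at which the simple affine roots of each simple factor take a common value. Conjugate by $t^y$. This replaces $\theta$ by $\theta'=\mathrm{Ad}(e^{2\pi iy})\theta$. On each factor, it turns $\Lambda$ into a constant vector times a power of $t$.

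The sum of these constant vectors is regular semisimple. Its centralizer, with the action of $\theta'$, is $L$-conjugate to $(T,\kappa)$. This is Kostant's theorem on cyclic elements; see [Spr], [RLYG] for the twisted case. We identify the centralizer with $T$.

For $\lambda\in X_*$, write $\lambda=\lambda_0+(1-\kappa)\mu$, with $\lambda_0$ rational and $\kappa$-fixed, and $\mu\in(1-\kappa)X_{*,\mathbb Q}$. Put
$$\gamma_\lambda=e^{2\pi i\mu}t^{\lambda_0}.$$
Then $\varsigma\gamma_\lambda=\kappa\gamma_\lambda$, so $\gamma_\lambda\in\mathbf L$, and its Kottwitz invariant is the class of $\lambda$.

The kernel of $\lambda\mapsto\gamma_\lambda$ is $(1-\kappa)(X^\kappa)^\perp$, which is the annihilator of $\check\Gamma$. So we have embedded $\Gamma$. As $\lambda_0$ is central, $\gamma_\lambda$ preserves the depth grading at $y$. Hence it normalizes $A$, lies in $N$, and preserves the base alcove.

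If $\gamma_\lambda$ maps to zero in $\Omega$, then $\lambda_0=0$ and $\gamma_\lambda\in A$. It fixes $\Lambda$, so it is central, and it is killed by $X^\kappa$. Thus it lies in $Z_1$.

Conversely, an element of $Z_1$ is killed by the saturated lattice $X^\kappa$. So it equals $e^{2\pi i\mu}$ with $\mu\in(1-\kappa)X_{*,\mathbb Q}$. It is also $\kappa$-fixed, so it equals $\gamma_\lambda$ for $\lambda=(1-\kappa)\mu$.

For such $\lambda$, and for $c$ as in (4.1), we have $\langle\nu,\lambda\rangle=-\langle\xi,\kappa\mu\rangle$. Hence $\lambda(c)=\xi(\gamma_\lambda)^{-1}$. ∎

### 4.2. An axiomatic framework

Let $R$ be the completed local ring of $\check A$ at $\chi$, and let $\mathbb K$ be its fraction field. Put $R'=R\otimes_{\mathcal O(\check A)}\mathcal O(\check A')$. Let $\check\Gamma$ act on $\check A'$ by translations through $\zeta$. Define
$$\mathcal M=\mathrm{QCoh}(\check A'/\check\Gamma)_\chi,\qquad\mathcal B=\mathrm{End}_{\mathrm{Rep}(\check\Gamma)}(\mathcal M).$$
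The subscript means support over $\chi$, and endofunctors act on the right.

By a *bimodule* we mean a continuous $\check\Gamma$-equivariant $R'$-bimodule that is finite free on each side. Bimodules form a full monoidal subcategory of $\mathcal B$. It is closed under extensions and has discrete mapping spaces.

For $w\in\widetilde W_\chi$, let $R_w$ be the graph bimodule of $\bar w$, tensored with a character of $\check\Gamma$ that extends $[w]$. The group $\check\Gamma/Z(\check L)^\theta$ permutes the local factors of $R'$ simply transitively. So $R_w$ is well defined up to isomorphism, and $\mathrm{End}(R_w)=R$.

For the same reason, an invertible object of $\mathcal B$ is determined up to shift by its action on $R'$ and by its $Z(\check L)^\theta$-weight.

For $s\in S_\chi$, let $\alpha_s\in R$ be an equation of the fixed locus of $s$. Let $B_s\subset R_1\oplus R_s$ be the ring of functions on the union of the two graphs.

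Suppose we are given the following data:

- a monoidal DG category $\mathcal H$ whose unit has endomorphism complex $R$;
- a monoidal functor $\mathbb V:\mathcal H\to\mathcal B$ that induces the identity on $R$;
- invertible objects $\nabla_w\in\mathcal H$, for $w\in\widetilde W_\chi$.

We impose five axioms.

- **(B)** $\nabla_1=\mathbf 1$, and $\nabla_v\nabla_w\simeq\nabla_{vw}$ if $\ell(vw)=\ell(v)+\ell(w)$.
- **(O)** The complex $\mathrm{Hom}(\mathbf 1,\nabla_w)$ vanishes for $w\ne1$.
- **(T)** For each $s\in S_\chi$ there are exact triangles $\mathbf 1\xrightarrow{i}\Xi_s\to\nabla_s$ and $\nabla_s^{-1}\to\Xi_s\xrightarrow{q}\mathbf 1$ with $qi=\alpha_s$.
- **(G)** The Koszul complexes $\nabla_w\otimes_R\mathbb C$ are compact and generate $\mathcal H$.
- **(V)** $\mathbb V(\nabla_w)$ is a shift of $R_w$.

**Proposition 4.2.1.** *These axioms determine $\mathcal H$ up to monoidal equivalence.*

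*Proof.* *Step 1: the generic fiber.* Let $\mathcal C$ be the small stable monoidal subcategory generated by the $\nabla_w^{\pm1}$. Invert the nonzero elements of $R$ in its Hom complexes. The left and right actions of $R$ on an invertible object differ by an automorphism of $R$. So the monoidal structure descends to the localization $\mathcal C_{\mathbb K}$.

In $\mathcal C_{\mathbb K}$, axiom (T) gives $\nabla_s^{-1}\simeq\nabla_s$. Together with (B), this yields $\nabla_v\nabla_w\simeq\nabla_{vw}$ for all $v,w$. By (O), the category $\mathcal C_{\mathbb K}$ is semisimple, with simple objects the shifts of the $\nabla_w$.

The shifts in (V) therefore form a homomorphism $\widetilde W_\chi\to\mathbb Z$, which vanishes on reflections. Shifting the $\nabla_w$ accordingly, we may assume $\mathbb V(\nabla_w)\simeq R_w$.

Call an object *filtered* if it is an iterated extension of the $\nabla_w$. For such $E$, the image $\mathbb VE$ is a bimodule. The isotypic decomposition in $\mathcal C_{\mathbb K}$ gives a grading
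$$\mathbb K\otimes_R\mathbb VE=\bigoplus_{w\in\widetilde W_\chi}(\mathbb VE)_w .$$
It is compatible with morphisms and products. So on filtered objects, $\mathbb V$ lifts to the ordinary monoidal category $\mathcal B^{\rm gr}$ of bimodules with such a generic grading.

*Step 2: full faithfulness.* Let $\mathcal T$ consist of the finite sums of products of objects $\nabla_w$ with $\ell(w)=0$ and of objects $\Xi_s$. We allow any $\Xi_s$ satisfying (T). Then $\mathcal T$ is closed under duals.

Its objects are filtered. Indeed, $\nabla_w\Xi_s$ is an extension of $\nabla_w$ and $\nabla_{ws}$ in some order: use the first triangle if $\ell(ws)>\ell(w)$, and the second otherwise.

By (O), a filtered object $E$ fits into a triangle $\mathbf 1^{\oplus m}\to E\to E'$, where $E'$ is filtered by objects $\nabla_w$ with $w\ne1$. So $\mathrm{Hom}(\mathbf 1,E)=R^m$, concentrated in degree zero.

The bimodule $\mathbb VE'$ is torsion-free and has no generic component of index $1$. Hence $\mathrm{Hom}_{\mathcal B^{\rm gr}}(R_1,\mathbb VE)=R^m$ as well. By duality, all Hom complexes in $\mathcal T$ are concentrated in degree zero, and $\mathbb V:\mathcal T\to\mathcal B^{\rm gr}$ is fully faithful.

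*Step 3: the image.* The two triangles in (T) embed $\mathbb V\Xi_s$ in $R_1\oplus R_s$. The image surjects onto both summands and meets $R_1$ in $\alpha_sR_1$. So it is the fiber product along an isomorphism $R_1/\alpha_s\simeq R_s/\alpha_s$. After rescaling one summand by a unit of $R$, it equals $B_s$.

Thus $\mathcal T$ is the full additive monoidal subcategory of $\mathcal B^{\rm gr}$ generated by the $B_s$ and by the $R_w$ with $\ell(w)=0$. This description does not involve $\mathcal H$.

*Step 4: reconstruction.* By Step 2, the inclusion of $\mathcal T$ extends to a fully faithful monoidal functor $K^b(\mathcal T)\to\mathcal H$. Its image contains every $\nabla_w$.

By (G), $\mathcal H$ is the ind-completion of the thick ideal of $K^b(\mathcal T)$ generated by the objects $E\otimes_R\mathbb C$. This recovers $\mathcal H$ as a non-unital monoidal category. A unit is unique when it exists [HA, §5.4.3]. ∎

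### 4.3. The automorphic side

We check the axioms for $\mathcal H^0_\chi$. For $w\in\widetilde W$ and any monodromy, let $\nabla_w$ be the suitably shifted $*$-extension of the cofree monodromic local system on $I\dot wI$. We use the following standard facts ([BY], [LY], [DLYZ]).

- These objects are invertible, and they multiply when the usual lengths add.
- For a simple reflection $s$ of $\widetilde W$, we have $\nabla_s\simeq\nabla_s^{-1}$ if $s$ is not integral for the given monodromy. If $s$ is integral, the rank one tilting object satisfies (T).

Axiom (O) is base change. Axiom (G) and the equality $\mathrm{End}(\mathbf 1)=R$ follow from the Mellin transform on each cell.

By the two facts, $\nabla_v\nabla_s\simeq\nabla_{vs}$ unless this step crosses an integral hyperplane back towards the base alcove. Following a reduced word for $w$, we obtain (B).

Let $s\in S_\chi$. Choose $v$ such that the $v$-translate of the base alcove has a face on the hyperplane of $s$, and is not separated from the base alcove by an integral hyperplane. Then $s=vs'v^{-1}$ with $s'$ simple, and $\nabla_s\simeq\nabla_v\nabla_{s'}\nabla_v^{-1}$. Conjugating the triangles for $s'$ gives (T).

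Let $I^-\subset\mathbf L$ be the ind-group opposite to $I^+$, with the character $\psi_\Lambda$. Let $\mathcal M'$ be the right $\chi$-monodromic part of
$$\mathrm D(\mathbf L/I^+)^{I^-,\psi_\Lambda}.$$
It carries commuting actions of $\Gamma$ on the left and of $\mathcal H^0_\chi$ on the right.

If $w$ does not preserve the base alcove, then $I^-\cap\dot wI^+\dot w^{-1}$ contains a negative simple affine root group. The character $\psi_\Lambda$ is nontrivial on it. So only the open Birkhoff cells contribute to $\mathcal M'$, as in [HNY]. By Lemma 4.1.2 and the Mellin transform,
$$\mathcal M'=\mathrm D(\Gamma\times^{Z_1}A)^{\chi\text{-mon}}=\mathrm{Rep}(\check\Gamma)\otimes_{\mathrm D(Z_1)}\mathrm{QCoh}(\check A)_\chi=\mathcal M .$$
This defines $\mathbb V$.

Convolution with $\nabla_w$ shifts the $\Omega$-grading by $[w]$. The right $\mathbf L$-action on $\Gamma I^-\backslash\mathbf L$ factors through $\mathbf L/Z_1$. So on $\Gamma$-invariants, this convolution is semilinear for $A/Z_1$ along $\bar w$. This says that it acts on $R'$ by $\bar w$, and (V) follows.

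### 4.4. The spectral side

For connected $H$, the axioms not involving $\mathbb V$ follow from Bezrukavnikov's theorem.

**Fact 4.4.1** ([Bez], [BR]). *Let $H$ be connected reductive. The completed unipotently monodromic affine Hecke category of its dual group is monoidally equivalent to the category of coherent sheaves on the completed Steinberg stack of $H$, compatibly with $R$. Wakimoto objects go to line bundles on the diagonal. The costandard object of a finite simple reflection goes to the structure sheaf of the closure of its graph.*

Take the images of the costandard objects, and apply local cohomology along the nilpotent locus. This is fully faithful and monoidal, since the Hom spaces are finite over the complete ring $R$. We obtain objects satisfying (B), (O), (T) and (G) for $H^\circ$.

These objects are words in the generators named in Fact 4.4.1, as prescribed by the Bernstein presentation of the affine braid group. So their formation commutes with automorphisms of $H^\circ$ that preserve the Borel pair. The length function may be defined by any alcove, because all alcoves are conjugate and the axioms are stable under conjugation.

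We pass from $H^\circ$ to $H$ in two steps.

First let $H_1=H^\circ\check T^\theta$. It is the product of $H^\circ$ and its own center, because $\check T^\theta$ centralizes a maximal torus of $H^\circ$. An $H_1$-equivariant sheaf is thus an $H^\circ$-equivariant sheaf with a compatible action of $Z(H_1)$. For $w\in X^*(\check T^\theta)\rtimes W(H^\circ)$, define $\nabla_w$ from the corresponding object for $H^\circ$, letting $Z(H_1)$ act by the translation part of $w$.

Next, $\mathcal S_\sigma$ is graded by $H/H_1$, and its neutral piece is the category for $H_1$. Identify $H/H_1$ with the subgroup of $W_{0,\chi}$ that preserves the positive roots of $H$. An element $g$ of this subgroup acts on $\mathfrak b_H/B_H$ over $\mathfrak h/H$. Its graph is an invertible object $\nabla_g$, and
$$\nabla_g\nabla_{g'}\simeq\nabla_{gg'},\qquad\nabla_g\nabla_w\nabla_g^{-1}\simeq\nabla_{gwg^{-1}}.$$
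Put $\nabla_{wg}=\nabla_w\nabla_g$. By Lemma 4.1.1, the axioms (B), (O), (T) and (G) now hold for $\mathcal S_\sigma$.

It remains to construct $\mathbb V$. Put $\mathcal Y=\check L\theta/\check L$ and $\widetilde{\mathcal Y}=\check B_L\theta/\check B_L$. By Jordan decomposition, the map $a\mapsto e^a\dot\chi\theta$ identifies $(\mathfrak h/H)^\wedge$ and $(\mathfrak b_H/B_H)^\wedge$ with the completions of $\mathcal Y$ and $\widetilde{\mathcal Y}$ over $\chi$.

Consider the twisted Steinberg section
$$\Sigma_{\rm sc}=\{u_1(a_1)\dot s_1\cdots u_l(a_l)\dot s_l\,\theta\}\subset\check L_{\rm sc}\theta,$$
where the $u_i$ are simple root subgroups. It consists of regular elements and is a section of the Chevalley map [Moh]. The Grothendieck–Springer square of $\check L_{\rm sc}\theta$ is Cartesian over the regular locus [XZ, §5.3]. So for $\Sigma=\Sigma_{\rm sc}\times\check S$ we have
$$\Sigma\times_{\mathcal Y}\widetilde{\mathcal Y}=\check A' .$$

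Let $c\in\check\Gamma$ be as in (4.1), and let $g\in\Sigma_{\rm sc}$. In $\check L\theta$ we have $cgc^{-1}=g'\cdot c\,\kappa(c)^{-1}$, where $g'\in\Sigma_{\rm sc}$ is obtained by rescaling the $a_i$. Hence
$$c\cdot(g,z)=(g',\,z\,e^{-2\pi i\xi_0})$$
defines an action of $\check\Gamma$ on $\Sigma$, and we get a map $\Sigma/\check\Gamma\to\mathcal Y$.

Let $\nu_{\rm sc}$ and $\xi_{\rm sc}$ be the projections of $\nu$ and $\xi$ to the derived algebra. In $\check L_{\rm sc}\theta$, conjugation by $e^{2\pi i\nu_{\rm sc}}$ sends $g$ to $e^{2\pi i\xi_{\rm sc}}g'$. So $c$ acts on $\check A'$ by translation by $(e^{-2\pi i\xi_{\rm sc}},e^{-2\pi i\xi_0})=\zeta(c)$. Therefore
$$(\Sigma/\check\Gamma)\times_{\mathcal Y}\widetilde{\mathcal Y}=\check A'/\check\Gamma .$$

Convolution now gives a $\mathrm{Rep}(\check\Gamma)$-linear action of $\mathcal S_\sigma$ on $\mathcal M$, which defines $\mathbb V$. Over the regular semisimple locus, the coherent kernel defining $\nabla_w$ is supported on the graph of $\bar w$. The group $Z(\check L)^\theta$ acts on it by $[w]$. This proves (V).

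Theorem 1.3.2 now follows from Proposition 4.2.1. ∎

## 5. Proofs - III

In this section we prove Theorem 1, Theorem 1.3.3 and Theorem 3.

### 5.1. Adding one term to a polar datum

Write $C(Q,x,r)=C^{K^+_{x,r},\psi_Q}$. For $r>0$, the vector group $\mathfrak L_{x,r}$ acts on this category. By Fourier transform, $C(Q,x,r)$ is a $K_x$-equivariant module over $\mathrm D(\mathfrak L_{x,-r})$.

**Lemma 5.1.1.** *Let $Z=Z_0t^{-r}\in\mathfrak L_{x,-r}$, with $Z_0$ semisimple. Put $Q'=Q+Z$, and let $K'_x$ be the group attached to $Q'$. Let $\Theta\subset K_x$ be the connected stabilizer of $Z$. For $r'<r$ close to $r$, the fiber of $C(Q,x,r)$ at $Z$ is naturally*
$$\mathrm D(\Theta)\otimes_{\mathrm D(K'_x)}C(Q',x,r').$$

*Proof.* Write $\mathfrak L=\mathfrak L'\oplus V''$, where $\mathfrak L'$ is the centralizer of $Z$. For $0\le d<r/2$, define subgroups $U_d\subset\Theta_d$ by
$$\mathrm{Lie}\,U_d=\mathfrak L'_{x,\ge r}\oplus V''_{\mathrm{depth}\ge r-d}\oplus V_{x,>0},$$
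$$\mathrm{Lie}\,\Theta_d=\mathfrak L'_{x,\ge0}\oplus V''_{\mathrm{depth}>d}\oplus V_{x,\ge0}.$$
For $d=0$, the category $C^{U_0,\psi_{Q'}}$ is the fiber at $Z$, and $\Theta_0=\Theta$. For $d$ close to $r/2$, we obtain $C(Q',x,r')$ and $K'_x$.

Let $d'$ be the next depth occurring in $V''$ after $d$, and suppose that $d'<r/2$. Then $\Theta_d$ normalizes $U_{d'}$. So it acts on the affine space of characters of $U_{d'}$ that extend $\psi_{Q'}|_{U_d}$.

The form $\psi_Z([a,b])$ pairs the parts of $V''$ of depths $d'$ and $r-d'$ perfectly. Hence this action is transitive, with stabilizer $\Theta_{d'}$. Therefore
$$C^{U_d,\psi_{Q'}}=\mathrm D(\Theta_d)\otimes_{\mathrm D(\Theta_{d'})}C^{U_{d'},\psi_{Q'}},$$
and we conclude by induction. ∎

### 5.2. Proof of Theorem 1

We extend the ground field freely. A nonzero module category over $\mathrm D(\mathbb A^m)$ has a nonzero fiber at some field-valued point, because pushforwards from such points generate $\mathrm D(\mathbb A^m)$. Likewise, a nonzero $A$-category has a nonzero $\chi$-monodromic part over some field.

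Since $C\ne0$, we have $C(0,0,r)\ne0$ for large $r$. Suppose inductively that $C(Q,x,r_0)\ne0$ for some $x$.

Consider the set of $(x,r)\in\mathcal A\times[0,r_0]$ with $C(Q,x,r)\ne0$. It is closed, because $K^+_{x,r}$ can only grow under a small perturbation of $(x,r)$. It is a union of facets of a locally finite rational arrangement, and it is stable under a cocompact lattice of translations of $\mathcal A$. So $r$ attains its minimum on this set at a rational point $x$.

Suppose that this minimum $r$ is positive. Conjugating by $t^x$, which changes $n$, we may assume $x=0$. Choose a point $Y_0t^{-r}\in\mathfrak L_{0,-r}$ with nonzero fiber, and let $Y_0=Z_0+E$ be its Jordan decomposition. The graded Jacobson–Morozov theorem gives a cocharacter $\lambda$ of $L^\theta$ that fixes $Z_0$ and gives $E$ positive weight.

Let $x'$ be a small positive rational multiple of $\lambda$, and put $Z=Z_0t^{-r}$. Then $\mathfrak L_{x',\ge r}\subset\mathfrak L_{0,\ge r}$, and $\psi_{Et^{-r}}$ vanishes on $\mathfrak L_{x',\ge r}$. Also, $V_{x',>0}$ is the sum of $V_{0,>0}$ and an isotropic subspace of $V_{0,0}$.

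The chosen fiber is a nonzero genuine $\mathrm{Heis}(V_{0,0})$-category. By Fact 2.2.1, its invariants under this isotropic subspace are nonzero. So $C(Q,x',r)$ has a nonzero fiber at $Z$.

By Lemma 5.1.1, $C(Q+Z,x',r')\ne0$ for some $r'<r$. By minimality of $r$, we have $Z\ne0$. We have thus added to $Q$ a new term of smaller pole order. All pole orders in a polar datum lie in $\frac1{|W|}\mathbb Z_{>0}$, so this can happen only finitely often.

We arrive at $C(Q,x,0)\ne0$. By Lemma 2.3.1(1), we may take $x$ in a chamber. Choosing $\chi$ then gives a type contained in $C$. ∎

### 5.3. Proof of Theorem 1.3.3

**Lemma 5.3.1.** *For every type $\tau$, the action functor $\mathrm D(\mathbf G)\otimes_{\mathrm D(K_x)}C^\tau\to C$ has a continuous right adjoint. This adjoint commutes with $\mathbf G$-linear functors in $C$.*

*Proof.* Take $x$ rational. Let $Q_{>r}$ be the sum of the terms of $Q$ with pole order $>r$, and let $K_x^{(r)}$ be the group attached to it. We prove the same assertion for
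$$\mathrm D(\mathbf G)\otimes_{\mathrm D(K_x^{(r)})}C(Q_{>r},x,r)\to C,$$
by descending induction through the finitely many values of $r$ at which the source changes.

For large $r$, the group $K_x^{(r)}$ is a parahoric. The claim follows from averaging and the ind-properness of $\mathbf G/K_x^{(r)}$.

For the inductive step, apply Lemma 5.1.1 with $Z=Q_rt^{-r}$. The functor from the new source to the old one is obtained by base change from the pushforward along $K_x^{(r)}/\Theta\to\mathfrak L_{x,-r}$. This map is finite, because semisimple orbits in a graded Lie algebra are closed [Vin]. So the required adjoint exists.

At $r=0$, we finish by projecting to the $\chi$-monodromic part. ∎

We now prove the theorem. The functor $C\mapsto(C^{\tau_\sigma})_\sigma$ commutes with colimits and with tensoring by DG categories. Its left adjoint is
$$(E_\sigma)_\sigma\mapsto\bigoplus_\sigma\mathrm D(\mathcal LG)^{\tau_\sigma}\otimes_{\mathcal H_{\tau_\sigma}}E_\sigma .$$
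By Corollary 2.1.4(2), the unit of the adjunction is an equivalence. The same corollary, applied over every $k$, shows that the left adjoint takes values in categories with restricted variation.

It remains to show that the counit $u:C'\to C$ is an equivalence when $C$ has restricted variation.

Let $m_C:B(C)\to C$ be the sum over $\sigma$ of the functors in Lemma 5.3.1. Then $B(u)$ is an equivalence, and $m_C^R\,u=B(u)\,m_{C'}^R$. So for $b\in B(C')$ and $c\in C'$,
$$\mathrm{Hom}(u\,m_{C'}b,\,uc)=\mathrm{Hom}(b,\,m^R_{C'}c)=\mathrm{Hom}(m_{C'}b,\,c).$$
The objects $m_{C'}b$ generate $C'$, so $u$ is fully faithful.

Consider the quotient $C/C'$. By Corollary 2.3.3 and the construction of $C'$, it contains no type whose parameter is defined over $\mathbb C$. It contains no other type, because $C$ contains none. By Theorem 1, the quotient is zero. ∎

### 5.4. Proof of Theorem 3

Let $P=MU$ be a parabolic, and let $\tau=(n,Q,x,\chi)$ be a type for $M$. After a small perturbation of $x$, it is also a type for $G$, with the same torus $A$. We claim that
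$$(C^{\mathcal LU})^\tau\simeq C^\tau\simeq(C_{\mathcal LU^-})^\tau.\tag{5.1}$$
We follow Raskin's argument for Iwahori invariants [Ras1].

Let $\gamma$ be a central cocharacter of $M$ defining $P$, and put $K_j=K^+_{x+j\gamma}$. These groups have triangular decompositions with a common middle factor $K_M$. As $j\to\infty$, the $U$-factor exhausts $\mathcal LU$ and the $U^-$-factor shrinks to $1$. The reverse happens as $j\to-\infty$. Hence
$$(C^{\mathcal LU})^{K_M,\psi_Q}=\lim_j\,\lim_{i\ge j}C^{K_j\cap K_i,\psi_Q}=\lim_{j\to\infty}C^{K_j,\psi_Q},$$
and likewise
$$(C_{\mathcal LU^-})^{K_M,\psi_Q}=\operatorname*{colim}_{j\to-\infty}C^{K_j,\psi_Q}.$$
The transition functors are averaging functors. By Corollary 2.3.3 they are equivalences on monodromic parts, which proves (5.1).

Let $C\ne0$ lie in the block of $\sigma$. The group $H$ has maximal torus $(\check T^\theta)^\circ$. So $\sigma$ is irreducible exactly when $A$ is central in $G$.

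If $A$ is not central, then $\tau_\sigma$ is a type for the proper Levi subgroup $Z_G(A)$. By (5.1), $C$ is not cuspidal.

Conversely, suppose that $C$ is not cuspidal. Apply Theorem 1 to a nonzero category $C_{\mathcal LU^-}$ for a proper parabolic. By (5.1), some $C_k$ contains a type whose torus $A$ is not central. By Corollary 2.1.4(2), this type has the irregular class of $\sigma$. So $\sigma$ is reducible. ∎
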